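\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\Omega}
\newcommand{\ei}{\lambda_1}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H^{n-1}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\sd}{\triangle}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

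\title[Generic Sharp Stability in Every Dimension]{Generic Sharp Stability for the Faber-Krahn and Isoperimetric Inequalities in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed Riemannian manifold $M$ and a volume $v\in(0,|M|)$, let $\W_0$ minimize the first Dirichlet eigenvalue $\ei$ among open sets of volume $v$. We prove that in every dimension, for almost every metric,
\[
|\W\sd\W_0|^2+\Big(\int|u_\W-u_{\W_0}|\Big)^2\le C\,[\ei(\W)-\ei(\W_0)]
\]
for all open sets $\W$ of volume $v$, where $u_\W$ is a normalized first eigenfunction. We also prove the sharp quantitative isoperimetric inequality for almost every metric and volume; generic sharp stability for this problem was known in dimensions at most seven. The minimizers are allowed to be singular, and no linear stability is assumed. The proofs rest on the fact that, whatever the metric, sharp stability can fail only in finitely many directions. As a by-product, all area-minimizing boundaries in $\R^n$ satisfy a quadratic stability inequality with a dimensional constant.
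\end{abstract}

\maketitle

\section{Introduction}

For an open subset $\W$ of a Riemannian manifold, let
\[
\ei(\W)=\inf_{u\in H^1_0(\W)\sm\{0\}}\frac{\int|\nabla u|^2}{\int u^2},
\]
and write $u_\W$ for any nonnegative minimizer with $\int u_\W^2=1$, extended by zero. In $\R^n$, balls minimize $\ei$ at fixed volume. Brasco, De Philippis, and Velichkov \cite{BDV} found the sharp quantitative form of this Faber-Krahn inequality: the deficit controls the square of the volume of the symmetric difference with a ball. Allen, Kriventsov, and Neumayer \cite{AKN,AKN2} showed that it also controls the squared $L^2$ distance between eigenfunctions, and treated the sphere and hyperbolic space as well. The Euclidean theory has since reached the higher spectrum \cite{BLNP}, the resolvent \cite{AKN3}, and computable constants \cite{GMR}.

On a general closed manifold minimizers exist but are not explicit, and much less is known. The basic tool has been the selection principle of Cicalese and Leonardi \cite{CL}, which uses regularity theory to replace an arbitrary competitor by a small smooth graph over a minimizer. In this way it is shown in \cite{AKN}, for the sum of $\ei$ and a small multiple of the torsional energy, that \emph{linear} stability (the estimate for graphs) implies \emph{nonlinear} stability (the estimate for all sets). The minimizer is assumed there to be smooth and unique up to isometry. This leaves two questions: how often does stability actually hold, and what happens when the minimizer is not smooth?

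For the perimeter, Chodosh, Engelstein, and Spolaor \cite{CES} answered the first question in dimensions $2\le n\le7$. They showed that the sharp inequality of Fusco, Maggi, and Pratelli \cite{FMP} can fail on a closed manifold, but that it holds for generic metrics and volumes. The restriction on $n$ comes from the second question. Isoperimetric regions can be singular when $n\ge8$ \cite{Niu}, and the Bernoulli problem which governs minimizers of $\ei$ has singular minimizing cones when $n\ge7$ \cite{DJ}. Nearby competitors are then not graphs, and there is no Banach manifold of shapes on which to run a transversality argument. To our knowledge, generic smoothness of minimizers is available only in a few further dimensions; see \cite{CMSW} for the Plateau problem.

This paper proves generic sharp stability for both problems in all dimensions. Fix a closed connected smooth Riemannian manifold $(M,g_0)$ of dimension $n\ge2$. We consider the metrics
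\begin{equation}\label{e:gomega}
g_\omega=g_0\big(e^{\sum_i\omega_ih_i}\,\cdot\,,\cdot\big),\qquad \omega\in[-1,1]^{\mathbb N},
\end{equation}
where $\{h_i\}$ is a rapidly decreasing sequence of trace-free symmetric endomorphism fields with dense span (see Section \ref{ss:metrics}). They all have the same volume measure, and they can be confined to any $C^\infty$ neighborhood of $g_0$. ``Almost every $\omega$'' refers to the product of the uniform probability measures.

\begin{theorem}\label{t:FK}
Let $v\in(0,|M|)$. For almost every $\omega$, the following holds on $(M,g_\omega)$. There are a minimizer $\W_0$ of $\ei$ among open sets of volume $v$ and a constant $C$ such that every open set $\W$ with $|\W|=v$ satisfies
\begin{equation}\label{e:FK}
|\W\sd\W_0|^2+\Big(\int|u_\W-u_{\W_0}|\Big)^2\le C\,[\ei(\W)-\ei(\W_0)].
\end{equation}
\end{theorem}

\begin{theorem}\label{t:iso}
For almost every $(\omega,v)\in[-1,1]^{\mathbb N}\times(0,|M|)$, the following holds on $(M,g_\omega)$. There are an isoperimetric region $E_0$ of volume $v$ and a constant $C$ such that every set $E$ with $|E|=v$ satisfies
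\begin{equation}\label{e:iso}
|E\sd E_0|^2\le C\,[P(E)-P(E_0)].
\end{equation}
\end{theorem}

In particular the minimizers are unique up to null sets. For each fixed $v$, both inequalities hold for a $C^\infty$-dense set of metrics (for \eqref{e:iso}, after rescaling the metric slightly). The exponent $2$ is optimal, as one sees by deforming a smooth piece of the boundary. Theorem \ref{t:iso} extends the generic result of \cite{CES} to $n\ge8$. We know of no earlier unconditional result like Theorem \ref{t:FK}, even for surfaces.

Behind both theorems is a statement about an arbitrary metric, which serves as the passage from linear to nonlinear stability when the minimizer may be singular. It says that the deficit controls the squared distance to a minimizer once finitely many linear measurements are added to it.

\begin{theorem}\label{t:finite}
Let $(M,g)$ be any closed connected smooth Riemannian manifold of dimension $n\ge2$.
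\begin{enumerate}
\item For every $v\in(0,|M|)$ and every minimizer $\W_0$ of $\ei$ of volume $v$, there are $\phi_1,\dots,\phi_N\in C^\infty(M)$ and $C$ such that for all open $\W$ with $|\W|=v$,
\[
|\W\sd\W_0|^2+\Big(\int|u_\W-u_{\W_0}|\Big)^2\le C\Big[\ei(\W)-\ei(\W_0)+\sum_{i=1}^N\Big(\int\phi_i\,(u_\W-u_{\W_0})\Big)^2\Big].
\]
\item For almost every $v$ and every isoperimetric region $E_0$ of volume $v$, there are $\phi_1,\dots,\phi_N\in C^\infty(M)$ and $C$ such that for all $E$ with $|E|=v$,
\[
|E\sd E_0|^2\le C\Big[P(E)-P(E_0)+\sum_{i=1}^N\Big(\int_E\phi_i-\int_{E_0}\phi_i\Big)^2\Big].
\]
\end{enumerate}
\end{theorem}

No smoothness or uniqueness of the minimizer is assumed here, and no torsion term is needed. The estimate which proves (2) also has a consequence for the Plateau problem.

\begin{theorem}\label{t:plateau}
There is a $c=c(n)>0$ such that if $E\subset\R^n$ minimizes perimeter under all compactly supported perturbations and $E\sd F\Subset B_R$, then
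\[
P(F;B_R)-P(E;B_R)\ge c\,\frac{|E\sd F|^2}{R^{n+1}}.
\]
\end{theorem}

This applies to every area-minimizing cone, whatever its singular set. For the Lawson cones it was proved, with explicit constants, by De Philippis and Maggi \cite{DM} and Liu \cite{Liu}.

Let us describe the proofs. The role of the generic metric is simple. The minimal energy is a semiconcave function of each $\omega_i$, so it is twice differentiable almost everywhere. At such a point, the first variation of the energy in the direction $\omega_i$ is a quantity on competitors whose deviation from its value at the minimizer is bounded by the square root of the deficit. Using convexity in a parameter to get generic uniqueness is an old idea (see, for example, Ma\~n\'e \cite{Mane}); we use it to second order. This controls countably many measurements, each with its own constant. The real task is to show that a sequence violating sharp stability is detected by one of them. Its normalized differences from the minimizer must neither oscillate away nor concentrate on the singular set.

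For $\ei$ we do this without any selection principle. If $u$ is a competitor and $u_0$ the minimizer, then $\max\{u,u_0\}$ is again minimal up to a quadratic error. If $u-u_0$ were negligible inside $\W_0$, this maximum would bend sharply near $\p\W_0$, and raising it inside $\W_0$ would save more than that error at no cost in volume. The argument uses only one smooth piece of $\p\W_0$. For the perimeter there is no interior to work in. We instead prove a weak Harnack inequality for the gap between two nested almost minimizers which is valid across their singular sets. It is a nonlinear version of the Harnack inequality of Bombieri and Giusti \cite{BG}; the use of the latter to compare nested minimizers goes back to Simon \cite{Simon}.

Some limitations should be noted. Our constants are not explicit, and unlike \cite{CES} we do not show that the set of good metrics contains an open dense set. The eigenfunctions in \eqref{e:FK} are compared in $L^1$. We do not know whether the $L^2$ distance of \cite{AKN} is controlled at a singular minimizer.

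The paper is organized as follows. Section \ref{s:setup} fixes notation and states the known results we use. Section \ref{s:key} contains the key estimate for $\ei$. In Section \ref{s:harnack} we prove the weak Harnack inequality and Theorem \ref{t:plateau}, and in Section \ref{s:iso} we apply it to isoperimetric regions. Theorems \ref{t:FK}, \ref{t:iso}, and \ref{t:finite} are proved in Section \ref{s:proofs}.

\section{Setup and definitions}\label{s:setup}

Throughout, $|\cdot|$ denotes Riemannian volume, $P$ perimeter, and $B_r(x)$ a geodesic ball. Constants $c,C$ may depend on the metric and on the minimizer under consideration, but never on the competitor.

\subsection{The family of metrics}\label{ss:metrics}
Let $\mathcal B$ be a countable base for the topology of $M$ consisting of small balls. Let $\{h_i\}$ be any sequence of smooth fields of trace-free $g_0$-symmetric endomorphisms of $TM$ such that:
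\begin{enumerate}[(a)]
\item for each $B\in\mathcal B$, the $h_i$ with compact support in $B$ span a $C^1$-dense subspace of all such fields with compact support in $B$;
\item $\sum_i\|h_i\|_{C^k}<\infty$ for every $k$.
\end{enumerate}
Such sequences exist by separability, and they may be multiplied by any positive constant. Define $g_\omega$ by \eqref{e:gomega} and set $k_i=\p_{\omega_i}g_\omega$. The exponential is a diffeomorphism from trace-free symmetric matrices onto positive matrices of determinant one. Therefore all $g_\omega$ have the same volume measure, and for each fixed $\omega$ and $B\in\mathcal B$,
\begin{equation}\label{e:dense}
\begin{gathered}
\text{the $k_i$ supported in $B$ span a $C^1$-dense subspace of the}\\
\text{$g_\omega$-trace-free symmetric $2$-tensors with compact support in $B$.}
\end{gathered}
\end{equation}

\subsection{Minimizers of the first eigenvalue}\label{ss:FKsetup}
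Fix a metric and $v\in(0,|M|)$. For nonnegative $f\in H^1(M)$ write $\W_f=\{f>0\}$, and let
\begin{equation}\label{e:relaxed}
\lambda=\min\Big\{\int|\nabla f|^2:\ f\in H^1(M),\ f\ge0,\ \int f^2=1,\ |\W_f|\le v\Big\}>0.
\end{equation}
We use the following part of the regularity theory of Lamboley and Sicbaldi \cite{LS}, which builds on \cite{AC}.

\begin{theorem}[\cite{LS}]\label{t:LS}
The minimum in \eqref{e:relaxed} is attained. Every minimizer $u_0$ is Lipschitz, the open set $\W_0=\{u_0>0\}$ has volume $v$, and $u_0$ is a first eigenfunction of $\W_0$ with eigenvalue $\lambda$. There are a $\Lambda>0$ and a ball $B_*$ centered on $\p\W_0$ in which $\W_0$ is a smooth domain, $u_0$ is smooth up to $\p\W_0$, and $|\nabla u_0|^2=\Lambda$ on $\p\W_0$.
\end{theorem}

So $\lambda$ is the least value of $\ei$ on open sets of volume $v$, and every open minimizer agrees almost everywhere with some $\{u_0>0\}$. Set
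\[
q(f,f')=\int\nabla f\cdot\nabla f'-\lambda ff',\qquad q(f)=q(f,f).
\]
Then $q(f)\ge0$ whenever $|\{f\ne0\}|\le v$.

\begin{lemma}\label{l:compact}
\begin{enumerate}
\item Two minimizers of \eqref{e:relaxed} whose positivity sets agree almost everywhere are equal.
\item If $|\W_j|=v$ and $\ei(\W_j)\to\lambda$, then a subsequence of $u_j=u_{\W_j}$ converges in $H^1$ to a minimizer $u_0$, and $|\{u_j>0\}\sd\W_0|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $q$ is nonnegative on functions vanishing a.e.\ outside $\W_0$. If $u_0,u_0'$ are as in (1), it follows that $q(u_0-u_0')=0$, and so $q((u_0-u_0')_\pm)=0$. Each of these two parts which is nonzero is a multiple of a minimizer, and so is positive a.e.\ in $\W_0$. Hence one of them vanishes, and the normalization gives $u_0=u_0'$.

In (2), a weak limit $u_0$ is a minimizer by Rellich's theorem and Fatou's lemma, and the convergence of the energies makes the convergence strong. Along a subsequence converging a.e.\ we have $|\W_0\sm\{u_j>0\}|\to0$. As $|\{u_j>0\}|\le v=|\W_0|$, the last claim follows.
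\end{proof}

We also recall that if $U$ is open, $0\le y\in H^1_0(U)$, and $-\Delta y=F\in L^2(U)$ in $U$, then
\begin{equation}\label{e:subsol}
\int\nabla y\cdot\nabla z\le\int_{\{y>0\}}Fz\qquad\text{for all } 0\le z\in H^1(M).
\end{equation}
For smooth $z$ this follows by testing with $z\min\{y/t,1\}$ and sending $t\to0$, and the general case follows by approximation.

\subsection{Almost minimizers of the perimeter}\label{ss:almost}
Here $M$ is either closed or $\R^n$, and $H\in\R$ and $\kappa\ge0$ are fixed. For a set of finite perimeter, $\p E$ denotes the support of the perimeter measure.

\begin{definition}\label{d:almost}
Let $0\le\e\le1$. A set $E$ is an \emph{$\e$-minimizer} in an open set $U$ of finite volume if for all $F$ with $E\sd F\Subset U$,
\[
P(E;U)-H|E\cap U|\le P(F;U)-H|F\cap U|+\e|E\sd F|+\kappa|E\sd F|^2.
\]
\end{definition}

Such sets are almost minimizers of the perimeter in the usual sense, uniformly on small balls. We list the standard facts that we need; see \cite[Part III]{Maggi} and \cite{Morgan}.
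\begin{enumerate}[({R}1)]
\item\label{r:density} For $x\in\p E$ and small $r$, both $|B_r(x)\cap E|$ and $|B_r(x)\sm E|$ are comparable to $r^n$, and $\cH(\p E\cap B_r(x))$ is comparable to $r^{n-1}$.
\item\label{r:reg} $\p E$ is the disjoint union of a $C^{1,\alpha}$ hypersurface $\Reg\p E$ and a closed set $\Sing\p E$ of dimension at most $n-8$. The mean curvature of $\Reg\p E$ differs from $H$ by at most $\e$.
\item\label{r:compact} Sequences of such sets subconverge in $L^1_{\rm loc}$. Their boundaries converge locally in Hausdorff distance, their perimeter measures converge weakly, and near regular points of the limit the boundaries converge as $C^{1,\alpha}$ graphs. The same holds after rescaling by radii $r_j\to0$, and the limit then minimizes perimeter in $\R^n$.
\end{enumerate}

Suppose now that $E_j$ and $G_j$ are $\e_j$-minimizers, possibly rescaled, with $\e_j\to0$ and with the same limit $E_\infty$. Put $\Sigma=\p E_\infty$; its regular part is smooth. Over any compact subset of $\Reg\Sigma$, both $\p G_j$ and $\p E_j$ are eventually graphs in the outer normal direction. We call the difference $w_j$ of the graph functions the \emph{gap}. Subtracting the two mean curvature equations shows that $w_j$ solves a linear elliptic equation in divergence form. Its right-hand side is $O(\e_j)$, and its coefficients converge in $C^{0,\alpha}$ to those of the Jacobi operator of $\Sigma$. Local boundedness, the Harnack inequality, and $C^{1,\alpha}$ estimates \cite[Chapter 8]{GT} then give the following.
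\begin{enumerate}[({R}4)]
\item\label{r:lin} Let $t_j>0$ with $t_j\ge\e_j$. Assume either that $w_j/t_j$ is bounded in $L^1_{\rm loc}(\Reg\Sigma)$, or that $w_j\ge0$, $\Reg\Sigma$ is connected, and $w_j(y_j)\le Ct_j$ at points $y_j$ of a compact subset of $\Reg\Sigma$. Then $w_j/t_j$ subconverges in $C^1_{\rm loc}(\Reg\Sigma)$ to a function $W$. If $\Sigma$ is a minimal hypersurface in $\R^n$ with second fundamental form $A$, then $|\Delta_\Sigma W+|A|^2W|\le2$ weakly on $\Reg\Sigma$.
\end{enumerate}

Finally, we need three facts about entire minimizers.

\begin{theorem}[\cite{BG,Simon}]\label{t:BG}
Let $E$ minimize perimeter in $\R^n$, with $\Sigma=\p E\neq\emptyset$.
\begin{enumerate}
\item $\Reg\Sigma$ is connected.
\item If $G\supset E$ is another minimizer and $\p G$ meets $\Sigma$, then $G=E$.
\item If $0\le W\in C^1(\Reg\Sigma)$ and $\Delta_\Sigma W\le2$ weakly on $\Reg\Sigma$, then $W\in L^1_{\rm loc}(\Sigma)$.
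\end{enumerate}
\end{theorem}

Part (1) is from \cite{BG}, and (2) is the strict maximum principle of \cite{Simon}. Part (3) follows from the weak Harnack inequality for positive supersolutions \cite[Theorem 6]{BG}. Indeed, for $x_0\in\Sigma$ the functions $\min\{W+R^2-|x-x_0|^2,k\}$ are bounded positive supersolutions on $\Reg\Sigma\cap B_R(x_0)$. They remain so across $\Sing\Sigma$, which has zero capacity because its $\mathcal H^{n-3}$ measure vanishes. Their integrals over a smaller ball are therefore bounded independently of $k$.

\section{The key estimate for the first eigenvalue}\label{s:key}

In this section $u_0$, $\W_0$, and $\Lambda$ are as in Theorem \ref{t:LS}. The main result is Proposition \ref{p:key}, which bounds the distance from a competitor to $u_0$ by the deficit and by the difference of the eigenfunctions on a compact subset of $\W_0$.

For nonnegative $f\in H^1(M)$, set
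\[
s(f)=|\W_f|-v,\qquad J(f)=q(f)+\Lambda s(f),\qquad b(f)=-q(f,u_0).
\]
The linear functional $b$ vanishes on $H^1_0(\W_0)$, and by \eqref{e:subsol} it is nonnegative on nonnegative functions. If $f$ is supported in $B_*$, then $b(f)=\sqrt\Lambda\int_{\p\W_0}f\,d\cH$. We measure the distance from $f$ to $u_0$ by
\[
D(f)=|\W_f\sd\W_0|+\|f-u_0\|_{L^1}+\|\nabla(f-u_0)\|_{L^2}^2+b(f).
\]
The gradient term is squared because it is of first order under displacements of the boundary. Since $\|w\|^2_{L^2}\le\gamma\|\nabla w\|_{L^2}^2+C_\gamma\|w\|_{L^1}^2$ for every $\gamma>0$, we have
\begin{equation}\label{e:L2small}
\|f-u_0\|_{L^2}^2=o(D(f))\qquad\text{as }D(f)\to0.
\end{equation}

\subsection{Three preliminary estimates}
We first show that $u_0$ minimizes $J$, without any constraint, up to a quadratic error.

\begin{lemma}\label{l:restore}
There are $\e_0,C>0$ such that $J(f)\ge-CD(f)^2$ whenever $f\ge0$ and $D(f)\le\e_0$.
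\end{lemma}

\begin{proof}
Choose a smooth vector field $\xi$ with compact support in $B_*$ and $\int_{\W_0}\dvg\xi=1$. Let $\Phi_t$ be its flow and $f_t=f\circ\Phi_{-t}$. Changing variables,
\[
s(f_t)=s(f)+t\int_{\W_f}\dvg\xi+O(t^2),\qquad J(f_t)=J(f)+tJ'(f)+O(t^2),
\]
where
\[
J'(f)=\int\big(|\nabla f|^2-\lambda f^2+\Lambda1_{\W_f}\big)\dvg\xi-2\,\nabla_{\nabla f}\xi\cdot\nabla f.
\]
Integration by parts gives $J'(u_0)=\int_{\p\W_0}(\Lambda-|\nabla u_0|^2)\,\xi\cdot\nu\,d\cH=0$.

Expand $J'(f)-J'(u_0)$ in $w=f-u_0$. All terms are immediately $O(D(f))$ except one of the form $\int_{\W_0}X\cdot\nabla w$, where $X$ is a fixed vector field, smooth up to $\p\W_0$ and supported in $\supp\xi$. By the divergence theorem, and as $w=f\ge0$ on $\p\W_0$, this term is at most $C\|w\|_{L^1}+C\int_{\p\W_0\cap\supp\xi}f\,d\cH$ in absolute value. If $\chi\in C_c^\infty(B_*)$ is a cutoff equal to $1$ on $\supp\xi$, the last integral is at most $Cb(\chi f)\le Cb(f)$. So $|J'(f)|\le CD(f)$.

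Since $\int_{\W_f}\dvg\xi=1+O(D(f))$, there is a $t$ with $|t|\le2|s(f)|\le 2D(f)$ and $s(f_t)=0$. For this $t$ we have $J(f_t)=q(f_t)\ge0$, and the lemma follows.
\end{proof}

The next two lemmas have counterparts in \cite[Sections 7.2 and 3.2]{AKN}, where the first is obtained from the boundary Harnack principle of \cite{AKS}. We give direct proofs.

\begin{lemma}\label{l:torsion}
Let $T\in H^1_0(\W_0)$ solve $-\Delta T=1$ in $\W_0$. Then $T\le C_0u_0$ for some constant $C_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: Nondegeneracy.} Let $x\in\W_0$ with $d=d(x,\p\W_0)$ small. Take a cutoff $\chi$ supported in $B_{d/2}(x)$, equal to $1$ on $B_{d/4}(x)$, with $|\nabla\chi|\le C/d$, and set $f=(1-\chi)u_0$. As $u_0$ is Lipschitz, $D(f)\le Cd^n$. By the equation for $u_0$ and the Harnack inequality, $q(f)=\int u_0^2|\nabla\chi|^2\le Cu_0(x)^2d^{n-2}$. Lemma \ref{l:restore} gives
\[
\Lambda|B_{d/4}(x)|\le Cu_0(x)^2d^{n-2}+Cd^{2n}.
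\]
Hence $u_0(x)\ge c_1d$ whenever $d\le r_1$, for some $c_1,r_1>0$.

By the Lipschitz bound, for a small fixed $\theta$ we have $u_0\ge\frac34c_1d$ on $B_{\theta d}(x)$. We also have $u_0\le\frac12c_1d$ on some ball of radius $\theta d$ contained in $B_{(1-\theta)d}(x)$, near the closest boundary point. The Poincar\'e inequality gives $\int_{B_{(1-\theta)d}(x)}|\nabla u_0|^2\ge cd^n$. Let $\Gamma$ be the Green's function of $B_d(x)$ with pole at $x$. As $\Gamma\ge cd^{2-n}$ on $B_{(1-\theta)d}(x)$ and $\int\Gamma\le Cd^2$, we obtain
\begin{equation}\label{e:green}
\int\Gamma|\nabla u_0|^2\ge c\int\Gamma .
\end{equation}

\emph{Step 2: Comparison.} Let $T'$ be the torsion function of a smooth open set $\W'\Subset\W_0$, extended by zero. It is continuous, $\Delta T'\ge-1$, and $T'\le\|T\|_{L^\infty}$. With $\beta=1/(2\max u_0)$, set $\Psi=T'-C_0(u_0-\beta u_0^2)$. Then $\Psi\le T'-C_0u_0/2$ and
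\[
\Delta\Psi\ge2C_0\beta|\nabla u_0|^2-1\qquad\text{in }\W_0.
\]
Suppose $\Psi$ has a positive maximum at $x$. Then $x\in\W_0$, and if $C_0$ is large then $d=d(x,\p\W_0)\le r_1$. Green's formula on $B_d(x)$ gives $\int\Gamma(2C_0\beta|\nabla u_0|^2-1)\le0$, which contradicts \eqref{e:green} for $C_0$ large. So $T'\le C_0u_0$ with $C_0$ independent of $\W'$, and we let $\W'$ increase to $\W_0$.
\end{proof}

In the rest of the section $\W$ is an open set of volume $v$, and we abbreviate
\[
u=u_\W,\qquad w=u-u_0,\qquad\delta=\ei(\W)-\lambda=q(u),\qquad b=b(u),\qquad D=D(u).
\]
Note that $|\W\sd\W_0|=2|\W_0\sm\W|\le2|\W_0\sm\W_u|$, and so
\begin{equation}\label{e:distD}
|\W\sd\W_0|+\|w\|_{L^1}\le2D.
\end{equation}

\begin{lemma}\label{l:L1}
There is a compact set $K_0\subset\W_0$ such that $\int_{\W_0}|w|\le C\big(b+\delta+\int_{K_0}|w|\big)$.
\end{lemma}

\begin{proof}
Let $\sigma=1_{\W_0}\sign w$, and let $\phi\in H^1_0(\W_0)$ solve $-\Delta\phi=\sigma$. By Lemma \ref{l:torsion}, $|\phi|\le C_0u_0$. Apply \eqref{e:subsol} first with $y=2C_0u_0-\phi$, $z=u$, and then with $y=u$, $z=2C_0u_0+\phi$. This gives
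\[
\int\sigma u\le\int\nabla\phi\cdot\nabla u+2C_0b,\qquad\int\nabla\phi\cdot\nabla u\le\lambda\int\phi u+2C_0b+3C_0\delta.
\]
Also $\int\sigma u_0=\lambda\int\phi u_0$. Therefore
\[
\int_{\W_0}|w|\le\lambda C_0\int u_0|w|+4C_0b+3C_0\delta.
\]
Take $K_0=\{u_0\ge1/(2\lambda C_0)\}$ and absorb the integral over $\W_0\sm K_0$ on the left.
\end{proof}

\subsection{The key estimate}

\begin{proposition}\label{p:key}
There are a compact set $K\subset\W_0$ and constants $\e_1,C>0$ such that if $D\le\e_1$, then
\[
D\le C\Big(\sqrt\delta+\int_K|w|\Big).
\]
\end{proposition}

\begin{proof}
We may assume that $D>0$ and $\delta\le D^2$.

\emph{Step 1: The maximum of $u$ and $u_0$ is almost minimal.} We have $s(u)\le0$ and $J(u)=\delta+\Lambda s(u)$, so Lemma \ref{l:restore} gives
\begin{equation}\label{e:ssmall}
J(u)\le D^2,\qquad|s(u)|\le CD^2.
\end{equation}
Let $\overline u=\max\{u,u_0\}=u_0+w_+$ and $\underline u=\min\{u,u_0\}$. As $0\le\underline u\le u_0$ and $b(u_0)=0$, we have $b(\underline u)=0$ and $b(\overline u)=b$. In particular $D(\overline u),D(\underline u)\le D$. Moreover $J(\overline u)+J(\underline u)=J(u)+J(u_0)=J(u)$. Applying Lemma \ref{l:restore} to $\underline u$, we get
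\begin{equation}\label{e:maxsmall}
J(\overline u)\le CD^2.
\end{equation}

\emph{Step 2: Raising $\overline u$ inside $\W_0$.} Fix $\eta\in(0,1)$; the constants $C$ in this step do not depend on $\eta$. Let $\Theta$ be a smooth function with $0\le\Theta'\le1$, $\Theta=0$ on $[0,\eta]$, and $\Theta'=1$ on $[2\eta,\infty)$. Set $\zeta=\Theta(u_0)$ and $\psi=u_0-\zeta$. Then $\zeta$ is smooth and supported in the compact set $K_\eta=\{u_0\ge\eta\}$, while $\psi\in H^1_0(\W_0)$, $0\le\psi\le2\eta$, and
\[
\int|\nabla\psi|^2\le\int\nabla u_0\cdot\nabla\psi=\lambda\int u_0\psi\le C\eta.
\]
Let $t=D/\sqrt\eta$ and $f=\overline u+t\psi$. The function $f$ has the same positivity set as $\overline u$, and $D(f)\le CD$. Since $q(u_0,\zeta)=0$,
\[
q(\overline u,\psi)=-b-q(w_+,\zeta)=-b+\int w_+(\Delta\zeta+\lambda\zeta)\le-b+C_\eta\int_{K_\eta}|w|.
\]
By Lemma \ref{l:restore} and \eqref{e:maxsmall},
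\[
-CD^2\le J(f)=J(\overline u)+2t\,q(\overline u,\psi)+t^2q(\psi)\le CD^2+2t\Big(-b+C_\eta\int_{K_\eta}|w|\Big).
\]
Dividing by $2t$, we arrive at
\begin{equation}\label{e:bsmall}
b\le C\sqrt\eta\,D+C_\eta\int_{K_\eta}|w|.
\end{equation}

\emph{Step 3: Conclusion.} We bound the remaining terms of $D$ by $b$. Expanding $q(u)$ and $J(\overline u)$ around $u_0$ gives
\[
\delta=q(w)-2b,\qquad J(\overline u)=q(w_+)-2b+\Lambda|\W_u\sm\W_0|.
\]
Together with \eqref{e:L2small} and \eqref{e:maxsmall}, this yields
\[
\|\nabla w\|_{L^2}^2+|\W_u\sm\W_0|\le Cb+o(D).
\]
By \eqref{e:ssmall}, the same bound holds for $|\W_0\sm\W_u|=|\W_u\sm\W_0|-s(u)$. Next, $\int_{M\sm\W_0}|w|\le|\W_u\sm\W_0|^{1/2}\|w\|_{L^2}=o(D)$. Adding the estimate of Lemma \ref{l:L1},
\[
D\le Cb+C\int_{K_0}|w|+o(D).
\]
Insert \eqref{e:bsmall}, choose $\eta$ and then $\e_1$ small, and absorb. The proposition follows with $K=K_0\cup K_\eta$.
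\end{proof}

\subsection{Blow-up analysis}
A sequence which violates sharp stability therefore leaves a trace inside $\W_0$.

\begin{proposition}\label{p:blowFK}
Let $\W_j$ be open sets of volume $v$ with $0<D_j\to0$ and $\delta_j=o(D_j^2)$. Along a subsequence, $w_j/D_j$ converges in $L^1_{\rm loc}(\W_0)$ and weakly in $W^{1,1}_{\rm loc}(\W_0)$ to a function $W\not\equiv0$ with $\Delta W+\lambda W=0$ in $\W_0$. Moreover,
\begin{equation}\label{e:cacc}
\int_K|\nabla w_j|^2=o(D_j)\qquad\text{for every compact }K\subset\W_0.
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $j$. By \eqref{e:subsol}, $\mu=\Delta u+(\lambda+\delta)u$ is a nonnegative measure, and $\int u_0\,d\mu=b+\delta\int uu_0\le2D$. In $\W_0$ we have $\Delta w=\mu-\lambda w-\delta u$. So $w/D$ is bounded in $L^1$, and its Laplacian is locally bounded as a measure. Consequently $w/D$ is bounded in $W^{1,p}_{\rm loc}(\W_0)$ for $p<n/(n-1)$, which gives the convergence. The limit is nonzero by Proposition \ref{p:key}.

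Let $\chi\in C^\infty_c(\W_0)$ with $0\le\chi\le1$, and put $f=u-\chi w\ge0$. Then $D(f)\le C_\chi D$ and $b(f)=b$. As $u_0$ is bounded below on $\supp\chi$, we have $|\W_f\sm\W_u|\le C_\chi\|w\|_{L^2}^2$. By Lemma \ref{l:restore} and \eqref{e:ssmall},
\begin{align*}
-C_\chi D^2\le J(f)-J(u)&\le q((1-\chi)w)-q(w)+C_\chi\|w\|_{L^2}^2\\
&\le-\int\chi|\nabla w|^2+C_\chi\big(\|w\|_{L^2}\|\nabla w\|_{L^2}+\|w\|_{L^2}^2\big).
\end{align*}
Now \eqref{e:cacc} follows from \eqref{e:L2small} and $\|\nabla w\|_{L^2}^2\le D$.

Finally, let $\phi\in C_c^\infty(\W_0)$. The function $u\phi$ lies in both $H^1_0(\W)$ and $H^1_0(\W_0)$, so $q(w,u\phi)=\delta\int u^2\phi$. By \eqref{e:cacc} and \eqref{e:L2small}, $q(w,w\phi)=o(D)$. Subtracting, $q(w,u_0\phi)=o(D)$. Thus $q(W,u_0\phi)=0$ for every $\phi$, which is the equation for $W$.
\end{proof}

\section{A weak Harnack inequality for nested almost minimizers}\label{s:harnack}

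We now turn to the perimeter, in the setting of Section \ref{ss:almost}. The goal of this section is to bound the volume between two nested almost minimizers in a ball by the size of their gap on a small portion of the boundary. The ball may contain singular points.

Let $E\subset G$ be $\e$-minimizers in $U$, with $0<\e\le1$. We call $B=B_r(x)$ \emph{admissible} if $r\le r_0$ and $B_{r/2}(x)$ meets $\p E$; the small radius $r_0$ is chosen below. By \ref{r:density}, there is a $c_0>0$ such that $\cH(\p E\cap B)\ge4c_0r^{n-1}$ for all admissible balls well inside $U$. We take $c_0$ so that this also holds, at all scales, for perimeter minimizers in $\R^n$. Define
\begin{gather*}
m(B)=\inf\Big\{t\ge0:\ \cH\big(\{y\in\p E\cap B:\ d(y,\p G)\le t\}\big)\ge c_0r^{n-1}\Big\},\\
\cN(B)=r^{n-1}\big(m(B)+\e r^2\big).
\end{gather*}
The infimum is attained when it is finite. Under rescaling, $\cN(B)$ behaves like a volume.

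\begin{proposition}\label{p:harnack}
There are $r_0,C>0$, depending only on $(M,g)$, $H$, and $\kappa$, such that every admissible ball $B=B_r(x)$ with $B_1(x)\subset U$ satisfies
\[
|(G\sm E)\cap B|\le C\,\cN(B).
\]
\end{proposition}

We begin with a covering lemma, which will be used again in Section \ref{s:iso}.

\begin{lemma}\label{l:cover}
Let $E_j\subset G_j$ be as in \ref{r:lin}, with $0<\e_j\le t_j$ and $w_j/t_j\to W$ locally uniformly on $\Reg\Sigma$. Assume that $W\in L^1_{\rm loc}(\Sigma)$, and let $S\subset\Sing\Sigma$ be compact. Then for every $\gamma>0$, the set $S$ can be covered by finitely many balls $B^i$, centered on $S$ and of a common radius $\rho\le\gamma$, such that $\sum_i\rho^{n-1}\le\gamma$ and, for all large $j$, the $B^i$ are admissible for $E_j$ and
\[
\sum_i\cN(B^i)\le\gamma t_j.
\]
\end{lemma}

\begin{proof}
Center the balls at a maximal $\rho/2$-separated subset of $S$. They have bounded overlap and lie in the $\rho$-neighborhood $S_\rho$ of $S$. By Chebyshev's inequality, $\Reg\Sigma\cap B^i$ contains a compact set of area at least $2c_0\rho^{n-1}$ on which $W\le(c_0\rho^{n-1})^{-1}\int_{\Sigma\cap B^i}W$. For large $j$, the graph of $\p E_j$ over this set lies in $B^i$ and has area at least $c_0\rho^{n-1}$, and $d(\cdot,\p G_j)\le2w_j$ on it. It follows that
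\[
\sum_i\rho^{n-1}+\limsup_{j\to\infty}\frac1{t_j}\sum_i\cN(B^i)\le C\int_{\Sigma\cap S_\rho}(W+1)\,d\cH.
\]
The right-hand side tends to zero with $\rho$, because $\cH(S)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:harnack}]
\emph{Step 1: One scale.} We claim that there are $r_0\le1/4$ and $C$ with the following property. For each admissible $B=B_r(x)$ with $B_{1/2}(x)\subset U$, there is a finite (possibly empty) family of admissible balls $B^i$, with centers in $\overline B$ and radii $r_i\le r/2$, such that
\begin{equation}\label{e:onescale}
\sum_ir_i^n\le\frac{r^n}2,\qquad\sum_i\cN(B^i)\le\frac{\cN(B)}2,\qquad\Big|(G\sm E)\cap B\sm\bigcup_iB^i\Big|\le C\,\cN(B).
\end{equation}

Suppose not, and take counterexamples with $r_0=1/j$ and $C=j$. Rescale so that the ball is $B_1$, and let $\e_j$ be the rescaled value of $\e$. Since the empty family fails, $t_j:=\cN(B_1)=m(B_1)+\e_j\to0$. By \ref{r:compact}, we may assume that $E_j\to E_\infty$ and $G_j\to G_\infty$, where $E_\infty\subset G_\infty$ minimize perimeter in $\R^n$ and $\Sigma=\p E_\infty$ meets $\overline B_{1/2}$.

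The perimeter measures converge and $\cH(\Sing\Sigma)=0$. So there is a compact set $Z\subset\Reg\Sigma$ such that, for large $j$, the part of $\p E_j\cap B_1$ not on the graph over $Z$ has area less than $c_0$. By the definition of $m(B_1)$, some point $y_j$ of this graph has $d(y_j,\p G_j)\le t_j$. Hence $\p G_\infty$ meets $\Sigma$, and $G_\infty=E_\infty$ by Theorem \ref{t:BG}(2).

The gap $w_j\ge0$ is therefore defined on compact subsets of $\Reg\Sigma$. As the graphs have small slope, it is at most $2t_j$ at the foot point of $y_j$. By Theorem \ref{t:BG}(1) and \ref{r:lin}, along a subsequence $w_j/t_j\to W\ge0$ with $\Delta_\Sigma W\le2$. Theorem \ref{t:BG}(3) shows that $W\in L^1_{\rm loc}(\Sigma)$.

Apply Lemma \ref{l:cover} with $S=\Sing\Sigma\cap\overline B_1$ and $\gamma=1/2$. The resulting balls satisfy the first two inequalities of \eqref{e:onescale} for large $j$. The set $\Sigma\cap\overline B_1\sm\bigcup B^i$ is a compact subset of $\Reg\Sigma$. By Hausdorff convergence of the boundaries, $(G_j\sm E_j)\cap B_1\sm\bigcup B^i$ therefore lies between the two graphs over a fixed compact subset of $\Reg\Sigma$. Its volume is $O(t_j)$, so the third inequality also holds with $C=j$ when $j$ is large. This contradiction proves the claim.

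\emph{Step 2: Iteration.} Apply the claim to $B$, then to each $B^i$, and so on. All centers remain within $2r\le1/2$ of $x$, so this is allowed. The balls of the $k$th generation have total volume at most $C2^{-k}r^n$, and their values of $\cN$ add up to at most $2^{-k}\cN(B)$. Hence
\[
|(G\sm E)\cap B|\le C\sum_{l<k}2^{-l}\cN(B)+C2^{-k}r^n,
\]
and we let $k\to\infty$.
\end{proof}

Below we repeatedly use the inequality
\begin{equation}\label{e:submod}
P(E\cup F)+P(E\cap F)\le P(E)+P(F),
\end{equation}
which also holds for relative perimeters.

\begin{proof}[Proof of Theorem \ref{t:plateau}]
By \eqref{e:submod} it suffices to treat $F\cup E$ and $F\cap E$ separately. Passing to complements, we may assume $F\supset E$. If $\p E$ misses $B_R$, the claim follows from the isoperimetric inequality. So let $x\in\p E\cap B_R$.

Take $H=\kappa=0$, and let $r_0$ be as in Proposition \ref{p:harnack}. After scaling, we may assume that $R\le r_0/4$ is a dimensional constant so small that $\cH(\p E\cap B_{4R}(x))\le c_0r_0^{n-1}$. Let $\delta=P(F;B_R)-P(E;B_R)$. As $|F\sm E|\le|B_R|$, it suffices to show that $|F\sm E|\le C\tau$ whenever $\sqrt\delta<\tau\le\tau_0(n)$.

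Let $G$ minimize $P(G;B_3)+\tau|G\sd F|$ among sets with $E\subset G\subset E\cup B_2$. Comparing with $F$ and using the minimality of $E$, we get $|G\sd F|\le\delta/\tau\le\tau$. If $F'\sd G\Subset B_2$, then $F'\cup E$ is a competitor, and $P(F'\cup E;B_3)\le P(F';B_3)$ by \eqref{e:submod}. So $G$ is a $\tau$-minimizer in $B_2$.

Let $B=B_{r_0}(x)$ and suppose that $t=\min\{m(B),R\}$ is positive. The set $Y$ of points $y\in\p E\cap B\sm B_{4R}(x)$ with $d(y,\p G)\ge t$ has area at least $2c_0r_0^{n-1}$. By \ref{r:density}, there are at least $ct^{1-n}$ disjoint balls $B_t(y)$ centered on $Y$. Each lies in $G$, is disjoint from $B_R$, and contains a volume $ct^n$ of the complement of $E$. Therefore $ct\le|G\sm F|\le\tau$. If $\tau_0$ is small, this gives $m(B)\le C\tau$. By Proposition \ref{p:harnack},
\[
|F\sm E|\le\tau+|(G\sm E)\cap B|\le C\tau.\qedhere
\]
\end{proof}

\section{Blow-up analysis at an isoperimetric region}\label{s:iso}

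This section proves the counterpart of Proposition \ref{p:blowFK} for the perimeter. Let $M$ be closed, and let $I(v)$ be the least perimeter of a set of volume $v$. The function $I$ is locally semiconcave on $(0,|M|)$ \cite{Bayle}, and so it has a second order Taylor expansion almost everywhere. As $I\ge0$, for almost every $v$ there are $H\in\R$ and $\kappa>0$ with
\begin{equation}\label{e:parabola}
I(v')\ge I(v)+H(v'-v)-\frac\kappa2(v'-v)^2\qquad\text{for all }v'\in[0,|M|].
\end{equation}
Fix such a $v$ and an isoperimetric region $E_0$ of volume $v$, and put $\Sigma=\p E_0$. We use Definition \ref{d:almost} with these $H,\kappa$ and with $U=M$. Set
\[
\cF(F)=P(F)-I(v)-H(|F|-v),\qquad\cG(F)=\cF(F)+\kappa(|F|-v)^2.
\]
Then $\cG(F)\ge\frac\kappa2(|F|-v)^2$ and $\cG(E_0)=0$. In particular $E_0$ is a $0$-minimizer. Note also that $\cF$ satisfies \eqref{e:submod}, and that
\begin{equation}\label{e:square}
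(|F|-v)^2-(|E|-v)^2\le2\big||E|-v\big|\,|E\sd F|+|E\sd F|^2.
\end{equation}

\begin{proposition}\label{p:blowiso}
Let $|E_j|=v$, $0<a_j=|E_j\sm E_0|\to0$, and $P(E_j)-I(v)=o(a_j^2)$. Along a subsequence, there are $\e_j$-minimizers $F_j$ with
\[
\e_j=o(a_j),\qquad|F_j\sd E_j|=o(a_j),\qquad\cG(F_j)=o(a_j^2),
\]
such that the graph functions $w_j$ of $\p F_j$ over $\Reg\Sigma$ satisfy $w_j/a_j\to w\not\equiv0$ in $C^1_{\rm loc}(\Reg\Sigma)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Selection.} Choose $\tau_j>0$ with $\cG(E_j)\le\tau_j^2$ and $\tau_j=o(a_j)$. As in Ekeland's principle \cite{Ekeland}, let $F_j$ minimize $\cG(F)+\tau_j|F\sd E_j|$. Then $\cG(F_j)\le\tau_j^2$ and $|F_j\sd E_j|\le\tau_j$. By \eqref{e:square}, $F_j$ is an $\e_j$-minimizer with $\e_j=(1+2\kappa)\tau_j$. We have $|F_j\sd E_0|\le3a_j$, so \ref{r:lin} gives $w_j/a_j\to w$ along a subsequence. It remains to show that $w\not\equiv0$.

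\emph{Step 2: A barrier.} Let $G_j$ minimize $\cG$ among sets containing $E_0\cup F_j$. For an arbitrary set $F$, put $F'=F\cup F_j$ and $F''=F'\cup E_0$. By \eqref{e:submod} and the almost minimality of $F_j$ and $E_0$,
\begin{align*}
\cF(F')&\le\cF(F)+\e_j|F_j\sm F|+\kappa|F_j\sm F|^2,\\
\cF(F'')&\le\cF(F')+\kappa|E_0\sm F'|^2.
\end{align*}
Taking $F=E_0$ in the first line shows that $\cG(G_j)\le\cG(E_0\cup F_j)\le Ca_j^2$. Hence
\[
|G_j\sm E_0|=|G_j|-v\le Ca_j.
\]
For general $F$, the set $F''$ is a competitor for $G_j$, so \eqref{e:square} gives
\[
\cF(G_j)\le\cF(F'')+Ca_j|G_j\sd F''|+\kappa|G_j\sd F''|^2.
\]
The sets $F_j\sm F$, $E_0\sm F'$, and $G_j\sd F''$ are disjoint subsets of $G_j\sd F$. Adding the three inequalities, we see that $G_j$ is a $t_j$-minimizer with $t_j=Ca_j$.

\emph{Step 3: No concentration on the singular set.} Let $W_j\ge0$ be the gap between $E_0$ and $G_j$. For each compact $Z\subset\Reg\Sigma$ and large $j$, we have $\int_ZW_j\le2|G_j\sm E_0|\le Ca_j$, with $C$ independent of $Z$. By \ref{r:lin}, along a subsequence $W_j/t_j$ converges locally uniformly to some $W\in L^1(\Sigma)$. Apply Lemma \ref{l:cover} with $S=\Sing\Sigma$, and then Proposition \ref{p:harnack} in each ball $B^i$. If $\gamma$ is small enough, for large $j$ we obtain
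\[
\Big|(F_j\sm E_0)\cap\bigcup_iB^i\Big|\le\sum_i|(G_j\sm E_0)\cap B^i|\le C\gamma t_j\le\frac{a_j}2.
\]
Since $|F_j\sm E_0|=a_j+o(a_j)$, at least $a_j/3$ of this volume lies outside the balls $B^i$. There it is enclosed between $\Sigma$ and the graph of $w_j$ over a fixed compact set $Z\subset\Reg\Sigma$. It follows that $\int_Zw_+>0$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

We first treat an arbitrary metric, and then show that for almost every metric the deficit controls enough measurements to rule out the limits found in Propositions \ref{p:blowFK} and \ref{p:blowiso}.

\subsection{Arbitrary metrics}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Choose a sequence $\phi_i\in C^\infty(M)$ which, for every $B\in\mathcal B$, contains a uniformly dense subset of $C_c^\infty(B)$. In each part we assume that the inequality fails with $N=C=j$ for every $j$.

In (1), let $u_0=u_{\W_0}$. We obtain sets $\W_j$ such that $\sqrt{\delta_j}$ and each $\int\phi_iw_j$ are $o(|\W_j\sd\W_0|+\|w_j\|_{L^1})$. The quantity in parentheses is positive and bounded. So $\delta_j\to0$ and $u_j\rightharpoonup u_0$, and Lemma \ref{l:compact} gives $D_j\to0$. By \eqref{e:distD}, Proposition \ref{p:blowFK} applies. Its limit satisfies $\int\phi_iW=0$ whenever $\supp\phi_i\subset\W_0$. This forces $W\equiv0$, a contradiction.

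In (2), take $v$ satisfying \eqref{e:parabola}. We obtain sets $E_j$ with $a_j>0$, $P(E_j)-I(v)=o(a_j^2)$, and $\int_{E_j}\phi_i-\int_{E_0}\phi_i=o(a_j)$ for each $i$. Then $1_{E_j}\rightharpoonup1_{E_0}$, and $a_j\to0$ by compactness in $BV$. Proposition \ref{p:blowiso} applies. As $|F_j\sd E_j|=o(a_j)$, its limit satisfies $\int_\Sigma\phi_iw\,d\cH=0$ whenever $\supp\phi_i$ misses $\Sing\Sigma$. Again this is a contradiction.
\end{proof}

\subsection{Generic metrics}
We handle the two problems together. A \emph{competitor} $X$ is either a function admissible in \eqref{e:relaxed}, with energy $\cE(X)=\int|\nabla X|^2$, or a set of finite perimeter and volume $v$, with energy $\cE(X)=P(X)$. These classes do not depend on $\omega$. Let $V(\omega)$ be the least energy for the metric $g_\omega$, and let $\delta(X)=\cE(X)-V(\omega)$. For a trace-free symmetric $2$-tensor $k$, set
\[
\ell_k(f)=-\int k(\nabla f,\nabla f),\qquad\ell_k(E)=-\frac12\int_{\p^*E}k(\nu,\nu)\,d\cH.
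\]

\begin{lemma}\label{l:lebesgue}
Fix $v$. For almost every $\omega$ and every $i$, there are constants $\alpha_i,C_i$ such that
\[
|\ell_{k_i}(X)-\alpha_i|\le C_i\sqrt{\delta(X)}\qquad\text{for all competitors with }\delta(X)\le1.
\]
\end{lemma}

\begin{proof}
Fix $i$, and let $g_t$ be the metric obtained by replacing $\omega_i$ with $\omega_i+t$. Since the volume measure does not change, the energies for $g_t$ are
\[
\cE_t(f)=\int|df|_{g_t}^2,\qquad\cE_t(E)=\int_{\p^*E}|\nu^\flat|_{g_t}\,d\cH,
\]
where the unit conormal $\nu^\flat$ and the measure $\cH$ are those of $g_\omega$. In both cases $\p_t\cE_t(X)|_{t=0}=\ell_{k_i}(X)$ and $|\p_t^2\cE_t(X)|\le C\cE(X)$. Only competitors of bounded energy matter in the infimum, so $V$ is a semiconcave function of $\omega_i$. It therefore has a second order Taylor expansion in $\omega_i$ almost everywhere. The function $V$ is continuous, so by Fubini's theorem this holds for almost every $\omega$, simultaneously for all $i$.

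At such a point there are $\alpha_i$ and $t_0>0$ such that, for $|t|\le t_0$ and $\delta(X)\le1$,
\[
V(\omega)+\alpha_it-Ct^2\le\cE_t(X)\le V(\omega)+\delta(X)+t\,\ell_{k_i}(X)+Ct^2.
\]
Take $t=\pm t_0\sqrt{\delta(X)}$, or let $t\to0^\pm$ if $\delta(X)=0$.
\end{proof}

In particular, $\ell_{k_i}(X)=\alpha_i$ for every minimizer $X$.

\begin{proof}[Proof of Theorem \ref{t:FK}]
Fix $\omega$ as in Lemma \ref{l:lebesgue}.

\emph{Step 1: Uniqueness.} Let $u_0,u_0'$ be minimizers of \eqref{e:relaxed}. By \eqref{e:dense}, the trace-free parts of $\nabla u_0\otimes\nabla u_0$ and $\nabla u_0'\otimes\nabla u_0'$ agree a.e. Taking norms, $|\nabla u_0|=|\nabla u_0'|$ a.e. Now $\nabla u_0\ne0$ a.e.\ in $\W_0$, because $\Delta u_0<0$ there, while $\nabla u_0=0$ a.e.\ outside $\W_0$; the same applies to $u_0'$. So the positivity sets agree a.e., and $u_0=u_0'$ by Lemma \ref{l:compact}.

\emph{Step 2: Stability.} Suppose that \eqref{e:FK} fails for every $C$. By Step 1, Lemma \ref{l:compact}, and \eqref{e:distD}, there are sets $\W_j$ with $0<D_j\to0$ and $\delta_j=o(D_j^2)$. Let $W$ be given by Proposition \ref{p:blowFK}. If $\supp k_i\subset\W_0$, then Lemma \ref{l:lebesgue} and \eqref{e:cacc} give
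\[
o(D_j)=\ell_{k_i}(u_j)-\ell_{k_i}(u_0)=-2\int k_i(\nabla u_0,\nabla w_j)+o(D_j).
\]
Hence $\int k_i(\nabla u_0,\nabla W)=0$. By \eqref{e:dense}, the symmetric product of $\nabla u_0$ and $\nabla W$ is a multiple of the metric at every point of $\W_0$. The symmetric product of two vectors $y,z$ has the eigenvalues $\frac12(y\cdot z\pm|y||z|)$, so $|\nabla u_0||\nabla W|=0$. Thus $\nabla W=0$, and the equation $\Delta W+\lambda W=0$ gives $W\equiv0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iso}]
The least perimeter is continuous in $\omega$ and in $v$, and hence jointly measurable. By Fubini's theorem, for almost every $(\omega,v)$ both \eqref{e:parabola} and the conclusion of Lemma \ref{l:lebesgue} hold, and $v\neq|M|/2$. Fix such a pair.

\emph{Step 1: Uniqueness.} Let $E_0,E_0'$ be isoperimetric regions of volume $v$. By \eqref{e:dense}, the trace-free parts of the tensor-valued measures $\nu\otimes\nu\,d\cH$ on $\p^*E_0$ and on $\p^*E_0'$ agree. Taking total variations, $\p^*E_0=\p^*E_0'$ up to an $\cH$-null set. It follows that $P(E_0\sd E_0')=0$ \cite[Chapter 16]{Maggi}. As $M$ is connected, $E_0'$ is either $E_0$ or its complement, and the latter is excluded by $v\ne|M|/2$.

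\emph{Step 2: Stability.} Suppose that \eqref{e:iso} fails for every $C$. By Step 1 and compactness, there is a sequence as in Proposition \ref{p:blowiso}; let $F_j$ and $w$ be as given there. We first correct the volume of $F_j$. Let $\Phi_t$ be the flow of a vector field $\xi$ with $\int_{E_0}\dvg\xi=1$. Since $|F_j|-v=o(a_j)$, there are $s_j=o(a_j)$ such that $F_j'=\Phi_{s_j}(F_j)$ has volume $v$. The first variation of $\cF$ at the $\e_j$-minimizer $F_j$ along $\xi$ is $O(\e_j)$, so
\[
\delta(F_j')=\cF(F_j')\le\cF(F_j)+C\e_j|s_j|+Cs_j^2=o(a_j^2).
\]
Also $\ell_{k_i}(F_j')-\ell_{k_i}(F_j)=O(s_j)$. Lemma \ref{l:lebesgue} now gives
\begin{equation}\label{e:ellsmall}
\ell_{k_i}(F_j)-\ell_{k_i}(E_0)=o(a_j)\qquad\text{for every }i.
\end{equation}

Choose $B\in\mathcal B$ with $\overline B$ disjoint from $\Sing\Sigma$, in which the signed distance $\varrho$ to $\Sigma$ is smooth and $w\not\equiv0$. Let $k$ be trace-free with compact support in $B$. As $w_j/a_j\to w$ in $C^1_{\rm loc}$, the quotient $(\ell_k(F_j)-\ell_k(E_0))/a_j$ converges. Its limit $L(k)$ is an integral over $\Sigma$ which is bilinear in $(k,\nabla k)$ and $(w,\nabla w)$, and so it is continuous in $k$ for the $C^1$ norm. By \eqref{e:ellsmall} and \eqref{e:dense}, $L\equiv0$. On the other hand, for $\phi\in C_c^\infty(B)$ and $k=\varrho\,\phi\,(d\varrho\otimes d\varrho-g_\omega/n)$, we have
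\[
L(k)=-\frac{n-1}{2n}\int_\Sigma\phi\,w\,d\cH.
\]
So $w\equiv0$ in $B$. This contradiction completes the proof.
\end{proof}

\end{document}
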